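\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\bu}{\mathbf u}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Double ergodic averages for amenable groups]{Hilbert space models and
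the pointwise convergence of double ergodic averages for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bourgain proved almost everywhere convergence for double ergodic averages over
$\Z$, and Lindenstrauss proved it for single averages over amenable groups. We
show that every countable amenable group has a F{\o}lner sequence $(F_n)$ such
that
\[
\frac1{|F_n|}\sum_{g\in F_n}f_1(T^gx)f_2(T^gS^gx)
\]
converges almost everywhere, for all commuting measure preserving actions $T,S$
and all $f_1,f_2\in L^2$. This is the pointwise form of the Roth theorem of
Bergelson, McCutcheon and Zhang. One can use a suitable subsequence of any
two-sided F{\o}lner sequence, any exhausting chain of finite subgroups, or the
balls of a group of polynomial growth. Along lacunary sequences we bound the
number of fluctuations, with constants that do not depend on the group.
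\end{abstract}

\maketitle

\section{Introduction}

This section contains the statements, their history, and an outline of the
proof.

\subsection{Main results}
Let $G$ be a countable amenable group with identity $e$. A \emph{system}
$(X,\mu,T,S)$ is a Lebesgue probability space with two measure preserving left
actions of $G$ such that $T^gS^h=S^hT^g$ for all $g,h\in G$. For a finite
nonempty set $F\subset G$ and functions $f_1,f_2$ on $X$, put
\begin{equation}\label{avg}
\A_F(x)=\frac1{|F|}\sum_{g\in F}f_1(T^gx)f_2(T^gS^gx).
\end{equation}
If $G$ is abelian, then $T$ and $TS$ are an arbitrary pair of commuting actions.

A sequence $(F_n)$ is \emph{F{\o}lner} if $|gF_n\triangle F_n|/|F_n|\to0$ for all
$g$, and \emph{two-sided F{\o}lner} if also $|F_ng\triangle F_n|/|F_n|\to0$. For
finite sets $K,F\subset G$ let
\[
\partial_KF=\{g\in G:\ KgK\text{ meets both }F\text{ and }G\setminus F\}.
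\]
Given a sequence $(F_n)$, we write
$B_n=\{e\}\cup\bigcup_{k\le n}(F_k\cup F_k^{-1})$ and $K_n=B_n^4$.

\begin{de}
A sequence $(F_n)$ of finite nonempty sets is \emph{lacunary}, with constants
$C_0\ge1$ and $0<\theta<1$, if
\begin{equation}\label{lac}
|\partial_{K_k}F_n|\le C_0\theta^{n-k}|F_n|\qquad(1\le k<n).
\end{equation}
A F{\o}lner sequence $(F_n)$ is \emph{regular} if there are a lacunary F{\o}lner
sequence $(F'_k)$ and integers $k(n)\to\infty$ with $F_n\subset F'_{k(n)}$ and
$\sup_n|F'_{k(n)}|/|F_n|<\infty$.
\end{de}

A sequence $(a_n)$ \emph{has $R$ jumps of size $\ep$} if there are
$n_1<n_1'\le n_2<n_2'\le\dots\le n_R<n_R'$ with $|a_{n_j}-a_{n'_j}|>\ep$ for all
$j$. Let $\NN_\ep(x)$ be the supremum of such $R$ for the sequence
$(\A_{F_n}(x))$.

\medskip
\noindent{\bf Theorem A:} {\em Let $(F_n)$ be lacunary with constants
$C_0,\theta$. There is $C=C(C_0,\theta)$ such that for every system, all
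measurable $f_1,f_2:X\to[-1,1]$ and all $0<\ep,\delta\le1/2$,
\[
\mu\Big\{x:\ \NN_\ep(x)>\frac{C}{\ep^2\delta}\log^3\frac1{\ep\delta}\Big\}
\le\delta .
\]}

The constant does not depend on $G$. The power $\ep^{-2}$ is optimal. Indeed, for
$G=\bigoplus\Z/2\Z$, a chain of subgroups and $f_2=1$, the averages form a
reverse martingale, which can follow a random walk with steps $\pm2\ep$ for
about $\ep^{-2}$ steps. Theorem A leads to the pointwise theorem.

\medskip
\noindent{\bf Theorem B:} {\em Let $(F_n)$ be a regular F{\o}lner sequence in $G$.
For every system and all $f_1\in L^{q_1}(\mu)$, $f_2\in L^{q_2}(\mu)$ with
$1/q_1+1/q_2\le1$, the averages $\A_{F_n}$ converge $\mu$ a.e. If $(F_n)$ is
lacunary and $f_1,f_2$ are bounded, then for $\mu$ a.e. $x$ the sequence
$(\A_{F_n}(x))$ has finite $\varrho$-variation for every $\varrho>2$.}

\medskip
\noindent{\bf Theorem C:} {\em Every countable amenable group has a regular
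F{\o}lner sequence. More precisely:
\begin{enumerate}
\item every two-sided F{\o}lner sequence has a lacunary subsequence;
\item every increasing sequence of finite subgroups with union $G$ is a lacunary
F{\o}lner sequence;
\item the cubes $[1,n]^d$ in $\Z^d$, and the balls of radius $n$ for any word
metric on a group of polynomial growth, are regular F{\o}lner sequences.
\end{enumerate}}

In particular, almost every orbit satisfies Roth's theorem with a limiting
frequency.

\medskip
\noindent{\bf Theorem D:} {\em Let $(F_n)$ be a regular F{\o}lner sequence,
$(X,\mu,T,S)$ a system and $A\subset X$ measurable. For $\mu$ a.e. $x\in A$ the
limit
\[
\lim_{n\to\infty}\frac{|\{g\in F_n:\ T^gx\in A,\ T^gS^gx\in A\}|}{|F_n|}
\]
exists and is positive.}

\medskip
Two questions are not settled here. We do not treat three or more functions, and
we do not know whether Theorem B holds for every tempered F{\o}lner sequence.

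\subsection{Background}

\subsubsection{Averages over the integers}
Mean convergence of $\frac1N\sum_{n\le N}f_1(T^nx)\cdots f_d(T^{dn}x)$ is due to
Host and Kra \cite{HK}. Tao \cite{Tao} extended it to commuting transformations
and Walsh \cite{Walsh} to nilpotent groups. Bourgain \cite{Bou} proved pointwise
convergence for $d=2$; variational versions are in \cite{DOP,BD}.

Huang, Shao and Ye \cite{HSY} used strictly ergodic models to get pointwise
convergence for every $d$ once a second averaging parameter is added, and they
removed that parameter for distal systems in \cite{HSY2}. Donoso and Sun
\cite{DS1,DS2} carried both results over to commuting transformations. For two
commuting transformations, Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST}
bounded the variation in norm.

Recent preprints of OpenAI give pointwise convergence for $d=3$, and for all $d$
when $T$ is mixing; see \cite{OAI2}. They also prove variational estimates for
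the triangular Hilbert transform \cite{OAI1}, which is the singular integral
attached to two commuting transformations. The case $G=\Z$ of Theorem B is the
ergodic counterpart of these estimates, and we claim no novelty for that case.

\subsubsection{Averages over amenable groups}
Lindenstrauss \cite{Lin} proved the pointwise theorem for one function along
tempered F{\o}lner sequences, which exist in every amenable group. Bergelson,
McCutcheon and Zhang \cite{BMZ} proved mean convergence of \eqref{avg} and the
corresponding recurrence theorem. Mean convergence for any number of commuting
actions is due to Zorin-Kranich \cite{ZK1}; see also Austin \cite{Aus}. The
closest pointwise result that we know for general $G$ is the return times theorem
\cite{ZK2}, in which the two orbits start from independent points. To our
knowledge, pointwise convergence of \eqref{avg} was not known for general $G$
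along any F{\o}lner sequence chosen independently of the system.

The methods for $\Z$ do not apply as they stand. The proof in \cite{Bou} uses the
Fourier transform, and those in \cite{DKST,OAI1} use the heat flow on the line. A
general amenable group has neither, and it has no doubling property: a set which
is almost invariant under $F_n$ may have to be far larger than $F_n$.

\subsection{Main ideas of the proof}
Each average \eqref{avg} is the inner product of two functions on $G$, one read
along an orbit of $T$ and one along an orbit of $TS$. We call these orbits lines.
The set on which the inner product is taken depends on the pair of lines, so the
martingale convergence theorem does not apply.

We build a model in which this dependence disappears. At each scale, we
approximate each line by regularized least squares from a common dictionary, which
grows as the scale decreases. Let $b^s$ be the vector of coefficients, where $s>0$
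is the regularization parameter. Three facts drive the proof.
\begin{enumerate}
\item The inner product of two lines is $\int_0^\infty\ip{b^s}{\tilde b^s}\,ds/s$.
\item Along one line and for fixed $s$, the vector $b^s$ moves by $\kappa$ only
$O(\kappa^{-2})$ times on average.
\item The dictionary can be chosen, with bounded average mass, so that the
covariance of $b^s$ over neighbouring lines is $O(s^{-1/3})$.
\end{enumerate}
By (2), the product $\ip{b^s}{\tilde b^s}$ has to be examined only when one of the
two lines moves. At such a moment the other line is a typical neighbour, so (3)
makes the product small for large $s$. The remaining values of $s$ are handled by
(2) alone.

For a chain of finite subgroups this is the whole proof. In general we place
$F_n$ between two levels of a random grid, one much finer and one much coarser.
The two lines share a dictionary only at the coarse level, while (3) is useful only
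at the fine level. Lemmas \ref{lem-error} and \ref{lem-max} bridge this gap.

Several ingredients have earlier sources. Splitting by the size of the spectrum and
counting jumps goes back to \cite{Bou}. Placing both functions in one Gram matrix
is taken from \cite{OAI1}. Accumulating structure by an energy decrement is as in
\cite{Tao,Walsh}, and our rule for enlarging the dictionary resembles online
spectral approximation \cite{CMP}. The random partitions are given by min-wise
hashing \cite{Bro}; for comparisons of averages with martingales see
\cite{NT,CW}. The last step is Calder\'on's transference \cite{Cal}.

\subsection{Organization of the paper}
Section \ref{sec-grid} introduces lines and the random grid. In Section
\ref{sec-deduce} we derive Theorems B and D from Theorem A, and check Theorem C.
The model is built in Section \ref{sec-model}, and Theorem A is proved in Section
\ref{sec-proof}. The appendix states the two ergodic theorems that we quote. The
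proof of Theorem A uses neither of them.

\section{Lines, cells and the random grid}\label{sec-grid}

Here and in Sections \ref{sec-model} and \ref{sec-proof} we fix a system,
functions $f_1,f_2:X\to[-1,1]$ and a point $x\in X$. For a finite nonempty
$Z\subset G$, the real space $L^2(Z)$ carries the normalized counting measure,
with inner product $\ip{\cdot}{\cdot}_Z$.

\subsection{Lines}
A \emph{site} is a point $w=(t,y)\in G\times G$. A \emph{flag} is a pair $p=(w,i)$
with $i\in\{1,2\}$; its \emph{type} is $i$ and its \emph{time} is $t$. The group
acts on flags by
\[
g((t,y),1)=((gt,y),1),\qquad g((t,y),2)=((gt,gy),2).
\]
The orbits are called \emph{lines}, and $\ell_i(w)$ is the line of $(w,i)$. A line
$\ell$ has exactly one flag $((t,y),i)$ at each time $t$, and we put
$M_\ell(t)=f_i(T^tS^yx)$. Thus $M_\ell:G\to[-1,1]$, and for $w=(t,y)$
\begin{equation}\label{inner}
\A_n(w):=\A_{F_n}(T^tS^yx)=\ip{M_{\ell_1(w)}}{M_{\ell_2(w)}}_{F_nt}.
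\end{equation}

\subsection{Cells and segments}
A \emph{grid} is a finite sequence of partitions of $G\times G$ into finite
rectangles $I\times J$, each refining the next. The members of the $k$-th
partition are the \emph{cells of level $k$}, and those of the last one are the
\emph{top cells}. Cells of different levels are regarded as different, even if
they are equal as sets. We write $Q'\supseteq Q$ only if the level of $Q'$ is at
least that of $Q$. A flag lies in a cell if its site does.

The \emph{segment} $\sigma_k(p)$ is the set of flags on the line of $p$ which lie
in the same cell of level $k$ as $p$. Segments also remember their level. A line is
\emph{full} in $Q=I\times J$ if its flags at all times $t\in I$ lie in $Q$. Let
$\LL(Q)$ be the set of these lines. A line of type 1 is full in every cell that it
meets, and
\begin{equation}\label{count}
|\LL(Q)|\le2|J|.
\end{equation}

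\subsection{The random grid}\label{ssec-random}
Fix a lacunary sequence $(F_n)$, a number $0<\ep\le1/2$ and a large integer $N$.
The letter $C$ denotes constants depending only on $C_0$ and $\theta$. Put
$\eta=\ep/100$, let $r\ge1$ be the least integer with
\[
\gamma:=C_0\theta^r/(1-\theta)\le\eta^2/4,
\]
and put $m=2r$. Thus $m\le C\log(1/\ep)$. An \emph{index} is an integer $n$ with
$m<n\le N$. For an index $n$, \eqref{lac} gives
\begin{equation}\label{interior}
F_n^\circ:=\{g:\ K_{n-r}gK_{n-r}\subset F_n\},\qquad
|F_n\setminus F_n^\circ|\le\gamma|F_n|.
\end{equation}

\begin{lem}\label{lem-hash}
There is a random sequence of partitions $\I_1,\I_2,\dots$ of $G$, each refining
the next, whose law is invariant under right translations, such that the atom
$\I_k(z)$ containing $z$ satisfies
\[
\I_k(z)\subset B_k^2z,\qquad
\PP\big(K_kz\not\subset\I_{k+r}(z)\big)\le\gamma .
\]
\end{lem}

\begin{proof}
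Let $\zeta_j(h)$, for $j\ge1$ and $h\in G$, be independent and uniform in $[0,1]$.
Let $\alpha_j(z)$ be the point of $F_j^{-1}z$ where $\zeta_j$ is smallest. Put
$z,z'$ in the same atom of $\I_k$ if $\alpha_j(z)=\alpha_j(z')$ for all $j\ge k$.
Then $z'\in F_kF_k^{-1}z$, and the invariance is clear.

The minimum of $\zeta_j$ on $F_j^{-1}K_kz$ is attained at $g^{-1}z$, where $g$ is
uniform in $K_kF_j$. If $K_kg\subset F_j$, then $g^{-1}z\in F_j^{-1}az$ for all
$a\in K_k$, so $\alpha_j$ is constant on $K_kz$. Otherwise
$g\in\partial_{K_k}F_j$, which has probability at most $C_0\theta^{j-k}$ when
$j>k$. Now sum over $j\ge k+r$.
\end{proof}

Let $(\J_k)$ be an independent copy of $(\I_k)$. The \emph{random grid} has the
levels $1\le k\le N+m$, and its cells of level $k$ are the sets
$\I_k(t)\times\J_{k+r}(y)$.

\begin{de}
Let $n$ be an index, $w$ a site and $g\in F_n$. Put $p_1=g(w,1)$ and
$p_2=g(w,2)$. We call $g$ \emph{good} for $(w,n)$ if
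\begin{enumerate}
\item[(G1)] $g\in F_n^\circ$;
\item[(G2)] $p_1$ and $p_2$ lie in the cell of level $n+m$ containing $w$, and
$\ell_2(w)$ is full in this cell;
\item[(G3)] $\ell_2(w)$ is full in the cell of level $n-m$ containing $p_2$.
\end{enumerate}
Let $D_n$ be the union of those cells of level $n-m$ in which every site has at
least $(1-\eta)|F_n|$ good elements. A flag $p$ is \emph{rich at $n$} if at least
half of the flags of $\sigma_{n+m}(p)$ have their site in $D_n$. The index $n$ is
\emph{captured at $w$} if $w\in D_n$ and both flags at $w$ are rich at $n$.
\end{de}

We keep the notation $p_1,p_2$, and we write $\E^*$ for
$|F_n|^{-1}\sum_{g\text{ good}}$. For good $g$,
\begin{equation}\label{sameseg}
\sigma_{n+m}(p_i)=\sigma_{n+m}(w,i)\qquad(i=1,2).
\end{equation}
For $w=(t,y)$ put
$\Gamma_n(w,g)=\ip{M_{\ell_1(w)}}{M_{\ell_2(w)}}_{\I_{n-m}(gt)}$.

\begin{lem}\label{lem-capture}
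Let $n$ be an index and $w=(t,y)$ a site.
\begin{enumerate}
\item The index $n$ is captured at $w$ with probability at least $1-5\eta$.
\item If $w\in D_n$, then $|\A_n(w)-\E^*\Gamma_n(w,g)|\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem-hash} and Markov's inequality, the following hold together
with probability at least $1-2\gamma-\eta/2\ge1-\eta$:
\begin{enumerate}
\item[(a)] $K_nt\subset\I_{n+r}(t)$;
\item[(b)] $K_{n+m}y\subset\J_{n+m+r}(y)$;
\item[(c)] all but $\eta|F_n|/2$ points $v\in F_ny$ satisfy
$K_{n-m}v\subset\J_{n-r}(v)$.
\end{enumerate}
Assume them. Let $w'=(t',y')$ lie in the same cell of level $n-m$ as $w$, and let
$g\in F_n^\circ$. Then $t'\in B_{n-r}^2t$ and $y'\in B_{n-r}^2y$, so
$gt'\in F_nt$ and $gy'\in F_ny$. By (a), $gt'\in\I_{n+m}(t)$. At a time
$z\in\I_{n+m}(t)$ the line $\ell_2(w')$ has second coordinate
$zt'^{-1}y'\in K_{n+m}y$. So (b) gives (G2). In the same way, (G3) holds if
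$v=gy'$ is as in (c). At most $(\gamma+\eta/2)|F_n|$ elements therefore fail to be
good for $(w',n)$. This shows that $\PP(w\notin D_n)\le\eta$.

Fix $i$, write $\sigma(w)=\sigma_{n+m}(w,i)$, and let
\[
\varphi(w,w')=\E\big[\,|\sigma(w)|^{-1}\,
\mathbf 1\{(w',i)\in\sigma(w),\ w'\notin D_n\}\big].
\]
This is invariant under right translation of both arguments by an element of
$G\times G$. Hence
$\sum_{w'}\varphi(w,w')=\sum_{w'}\varphi(w',w)=\PP(w\notin D_n)\le\eta$. The left
side is the expected proportion of $\sigma(w)$ outside $D_n$. So $(w,i)$ fails to
be rich with probability at most $2\eta$.

(2) Let $O$ be the union of the atoms of $\I_{n-m}$ contained in $F_nt$. It
contains $gt$ for every good $g$, by (G1). The sum of
$M_{\ell_1(w)}M_{\ell_2(w)}$ over $O$ equals $\sum_{g:\,gt\in O}\Gamma_n(w,g)$.
Thus each element of $F_n$ which is not good causes an error of at most $1/|F_n|$.
\end{proof}

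\section{From Theorem A to Theorems B, C and D}\label{sec-deduce}

\subsection{Proof of Theorem B assuming Theorem A}
We may assume that $f_1,f_2$ are real.

\subsubsection{Lacunary sequences and bounded functions}
Suppose $|f_1|,|f_2|\le1$. Apply Theorem A with $\ep=2^{-j}$ and $\delta=j^{-2}$.
By the Borel--Cantelli lemma, for a.e. $x$ we have
$\NN_{2^{-j}}(x)\le C4^jj^5$ for all large $j$. Hence
$\sum_j2^{-j\varrho}\NN_{2^{-j}}(x)<\infty$ for every $\varrho>2$. This gives
finite $\varrho$-variation, and in particular convergence.

\subsubsection{Regular sequences and bounded functions}
Let $F_n\subset F'_{k(n)}$ and $|F'_{k(n)}|\le C_1|F_n|$ be as in the definition.
Let $\bar f$ be the mean limit from Theorem \ref{thm-BMZ}. For a finite nonempty
$H\subset G$, consider
\[
\frac1{|F'_k|}\sum_{g\in F'_k}|\A_{Hg}(x)-\bar f(x)|^2 .
\]
When the square is expanded, this becomes a finite linear combination of averages
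of the form \eqref{avg} over $F'_k$, with coefficients depending only on $x$. So it
converges a.e. to a function $\psi_H$, and
$\int\psi_H\,d\mu\le\sup_g\|\A_{Hg}-\bar f\|_2^2$. By the F{\o}lner property,
$\A_{F_n}-|F_n|^{-1}\sum_{g\in F_n}\A_{Hg}\to0$. Therefore
\[
\limsup_n|\A_{F_n}-\bar f|^2\le C_1\psi_H\quad\text{a.e.}
\]
If $(H_j)$ is a F{\o}lner sequence, then so is $(H_jg_j)$ for any choice of the
$g_j$. Theorem \ref{thm-BMZ} thus gives $\int\psi_{H_j}\,d\mu\to0$, and so
$\A_{F_n}\to\bar f$ a.e.

\subsubsection{Unbounded functions}
We may assume $1/q_1+1/q_2=1$. By \eqref{lac},
$|\bigcup_{j<k}F_j'^{-1}F'_k|\le(1+C_0)|F'_k|$, so $(F'_k)$ is tempered. Let
$f_1',f_2'$ be truncations of $f_1,f_2$, with averages $\A'_F$. H\"older's
inequality and Theorem \ref{thm-Lin}, applied to $T$ and $TS$ along $(F'_k)$, give
\[
\int\limsup_n|\A_{F_n}-\A'_{F_n}|\,d\mu\le
C_1\big(\|f_1-f_1'\|_{q_1}\|f_2\|_{q_2}+\|f_1\|_{q_1}\|f_2-f_2'\|_{q_2}\big).
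\]
The right side can be made arbitrarily small. \qed

\subsection{Proof of Theorem C}
Two-sided F{\o}lner sequences exist in every countable amenable group \cite{OW}.
The set $\partial_KF$ is covered by the sets $a^{-1}Fb^{-1}\triangle F$ with
$a,b\in K$. So $|\partial_KF_n|/|F_n|\to0$ along such a sequence, for each finite
$K$. We can thus choose a subsequence inductively so that, after renumbering,
$|\partial_{K_{n-1}}F_n|\le2^{-n}|F_n|$. This proves (1). In (2) all the boundaries
in \eqref{lac} are empty.

For (3), the cubes $[1,2^k]^d$ are plainly lacunary. In a group of polynomial
growth, the balls $B(n)$ satisfy $|B(2n)|\le c|B(n)|$ by the theorems of Gromov and
Bass--Guivarc'h. We recall the standard estimate for annuli; see \cite{Tes}. Let
$a_j=|B(n+j)\setminus B(n-j)|$, where $1\le j\le n/3$. In the sphere of radius
$n-3j$, take a maximal set with mutual distances greater than $2j$. The balls of
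radius $6j$ about its points cover the annulus counted by $a_j$. The balls of
radius $j$ are disjoint, and lie in the annulus counted by $a_{5j}$ but outside
that counted by $a_j$. So $a_j\le c^3(a_{5j}-a_j)$. Iteration gives
$a_j\le c'(j/n)^\alpha|B(n)|$ for some $c',\alpha>0$, and by doubling this extends
to all $j\le8n$. Hence $(B(n))$ is F{\o}lner, $(B(2^k))$ is lacunary, and $(B(n))$
is regular. \qed

\subsection{Proof of Theorem D}
The limit exists a.e. by Theorem B. Let $A_0$ be the set of $x\in A$ where it is
zero. Integrating over $A_0$, we get
\[
\frac1{|F_n|}\sum_{g\in F_n}
\mu\big(A_0\cap(T^g)^{-1}A_0\cap(T^gS^g)^{-1}A_0\big)\to0 .
\]
So $\mu(A_0)=0$ by Theorem \ref{thm-BMZ}. \qed

\section{The Hilbert space model}\label{sec-model}

In this section the grid is arbitrary. Fix a top cell $P$. All cells, segments and
flags are taken in $P$, so there are $2|P|$ flags. Given weights $\omega(Q)\ge0$,
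we write $\mass(Q)=\sum_{Q'\supseteq Q}\omega(Q')$. Given a Euclidean space
$\HH_0$, we put
\[
\HH=L^2\big((0,\infty),\tfrac{ds}s;\HH_0\big),
\]
and bold letters denote elements $\bb=(b^s)_{s>0}$ of $\HH$.

\begin{prop}\label{prop-model}
There are weights $0\le\omega(Q)\le1/3$, a Euclidean space $\HH_0$, and vectors
$b^s_{k,k'}(p)\in\HH_0$ for all levels $k\le k'$, with the following properties.
The vector $b^s_{k,k'}(p)$ is continuous in $s$ and depends on $p$ only through
$\sigma_k(p)$. Write $b^s_k=b^s_{k,k}$, and let $b^s(\ell,Q)$ be its value on the
segment of a line $\ell$ in a cell $Q$ of level $k$.
\begin{enumerate}
\item We have $\sum_Q\omega(Q)|Q|\le2|P|$. Also
$|b^s(\ell,Q)|^2\le\min(1,s\mass(Q))$ and $\|\bb(\ell,Q)\|\le1$.

\item Let $p,p'$ be flags on lines $\ell,\ell'$, lying in one cell of level $k'$ in
which $\ell$ is full. If $\sigma_k(p)$ and $\sigma_k(p')$ have the same set of
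times $Z$, then
\[
\ip{\bb_{k,k'}(p)}{\bb_{k,k'}(p')}=\ip{M_\ell}{M_{\ell'}}_Z .
\]

\item For every cell $Q=I\times J$, every $s>0$ and every $\xi\in\HH_0$,
\[
\frac1{2|J|}\sum_{\ell\in\LL(Q)}\ip{\xi}{b^s(\ell,Q)}^2\le2s^{-1/3}|\xi|^2 .
\]

\item For every $s>0$ and $j\ge1$,
\[
\sum_k\sum_p|b^s_{k,k+j}(p)-b^s_k(p)|^2\le2j|P|,\qquad
\sum_k\sum_p|b^s_{k+j}(p)-b^s_k(p)|^2\le2j|P| .
\]

\item For all $s,\kappa>0$ there is a family of \emph{stopping} segments,
containing all segments of the top level, whose other members have total size at
most $2|P|\kappa^{-2}$, and such that $|b^s_k(p)-b^s_{k'}(p)|\le2\kappa$ whenever
$k\le k'$ and no $\sigma_j(p)$ with $k\le j<k'$ is stopping. The same holds for the
restriction of $\bb_k(p)$ to $s\in[1/s_0,s_0]$, in the norm of $\HH$, with the bound
$4|P|\kappa^{-2}\log s_0$.
\end{enumerate}
\end{prop}

The proof occupies the rest of the section.

\subsection{Least squares}
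For the moment let the weights be arbitrary. Let $\HH_0$ be the Euclidean space
with one coordinate for each pair $(Q,\ell)$ with $\ell\in\LL(Q)$. Let $\HH_Q$ be
the subspace spanned by the coordinates $(Q',\ell)$ with $Q'\supseteq Q$. For
$\xi\in\HH_0$ define a function on $G$ by
\[
W\xi=\sum_{Q=I\times J}\ \sum_{\ell\in\LL(Q)}
\Big(\frac{\omega(Q)}{2|J|}\Big)^{1/2}\xi(Q,\ell)\,M_\ell .
\]
For a segment $\sigma$ of a line $\ell$, with set of times $Z$, put
\[
\cost^s_\sigma(\xi)=\|M_\ell-\sqrt s\,W\xi\|_Z^2+|\xi|^2 .
\]
We define $b^s_{k,k'}(p)$ as the minimizer of $\cost^s_{\sigma_k(p)}$ on
$\HH_{Q'}$, where $Q'$ is the cell of level $k'$ containing $p$.

Regard $W$ as an operator $\HH_{Q'}\to L^2(Z)$, and put $V=WW^*$. The minimizer and
the minimum are
\begin{equation}\label{ridge}
\sqrt s\,W^*(1+sV)^{-1}M_\ell\qquad\text{and}\qquad
\ip{M_\ell}{(1+sV)^{-1}M_\ell}_Z .
\end{equation}
The minimum is at most $\cost^s_\sigma(0)\le1$, and $\|V\|\le\mass(Q')$ by
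\eqref{count}. This gives the bound on $|b^s|$ in (1). Since
$\int_0^\infty v(1+sv)^{-2}ds=1$ for $v>0$, two functions $M,M'\in L^2(Z)$ with
minimizers $b^s,\tilde b^s$ satisfy
\begin{equation}\label{isometry}
\int_0^\infty\ip{b^s}{\tilde b^s}\frac{ds}s=\ip{\Pi M}{M'}_Z,
\end{equation}
where $\Pi$ is the orthogonal projection onto the range of $W$. In particular
$\|\bb\|\le1$.

\subsection{The energy decreases along lines}
Fix $s$. For a segment $\sigma$ in a cell $Q$ of the same level, let $b(\sigma)$
and $E(\sigma)$ be the minimizer and the minimum of the cost on $\HH_Q$. As the
cost is quadratic,
\begin{equation}\label{convex}
\cost^s_\sigma(\xi)\ge E(\sigma)+|\xi-b(\sigma)|^2\qquad(\xi\in\HH_Q).
\end{equation}
The number $|\sigma|\cost^s_\sigma(\xi)$ is a sum of nonnegative terms over the
flags of $\sigma$. So disjoint segments $\sigma'\subset\sigma$ of lower levels
satisfy
\begin{equation}\label{additive}
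\sum_{\sigma'}|\sigma'|\cost^s_{\sigma'}(b(\sigma))\le|\sigma|E(\sigma).
\end{equation}
Put $E_k=\sum_pE(\sigma_k(p))\in[0,2|P|]$. For $k<k'$, the definition of the
minimizer and \eqref{additive} give
\begin{equation}\label{chain}
\sum_p\cost^s_{\sigma_k(p)}(b^s_{k,k'}(p))\le
\sum_p\cost^s_{\sigma_k(p)}(b^s_{k'}(p))\le E_{k'} .
\end{equation}
The spaces $\HH_Q$ increase as the cells decrease. By \eqref{convex}, both
$\sum_p|b^s_{k,k'}(p)-b^s_k(p)|^2$ and $\sum_p|b^s_{k'}(p)-b^s_k(p)|^2$ are
therefore at most $E_{k'}-E_k$. Telescoping proves (4).

For (5), declare the top segments to be stopping. If $\sigma$ is stopping, declare
stopping also its \emph{successors}, the maximal segments $\sigma'\subset\sigma$ of
lower level with $|b(\sigma')-b(\sigma)|>\kappa$. By \eqref{convex} and
\eqref{additive}, the successors satisfy
\[
\sum_{\sigma'}|\sigma'|\big(E(\sigma')+\kappa^2\big)\le|\sigma|E(\sigma).
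\]
Summing over all stopping $\sigma$ gives the bound on the total size. If no
$\sigma_j(p)$ with $k\le j<k'$ is stopping, let $\sigma$ be the stopping segment of
$p$ of least level $\ge k'$. Then $b^s_k(p)$ and $b^s_{k'}(p)$ are both within
$\kappa$ of $b(\sigma)$. The last assertion of (5) follows in the same way, after
\eqref{convex} and \eqref{additive} are integrated over $[1/s_0,s_0]$ against
$ds/s$.

\subsection{The choice of the weights}
We choose the weights from the top level down. For $Q=I\times J$, let $V_Q^-$ be
the operator $WW^*$ on $L^2(I)$ formed from the coordinates of the cells strictly
above $Q$, and let
\[
\Sigma_Q=\frac1{2|J|}\sum_{\ell\in\LL(Q)}M_\ell\otimes M_\ell
\quad\text{on }L^2(I).
\]
Then $0\le\Sigma_Q\le1$, and the operator formed from $\HH_Q$ is
$V_Q=V_Q^-+\omega(Q)\Sigma_Q$. For $j\ge1$, say that \emph{$j$ fails at $Q$} if the
inequality $\Sigma_Q\le2^{-j}(1+8^jV_Q^-)$ is false. Put
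\[
\omega(Q)=\sum_{j\text{ fails at }Q}4^{-j}\le\tfrac13 .
\]
Then $\Sigma_Q\le2^{-j}(1+8^jV_Q)$ for every $j\ge0$. It follows that
\begin{equation}\label{dominate}
\Sigma_Q\le2s^{-1/3}(1+sV_Q)\qquad(s>0).
\end{equation}

\subsubsection{Proof of (3)}
We may assume $\xi\in\HH_Q$. Put $\mathsf R=(1+sV_Q)^{-1}$. By \eqref{ridge} and
\eqref{dominate}, the left side of (3) is
\[
s\ip{\Sigma_Q\mathsf RW\xi}{\mathsf RW\xi}_I
\le2s^{-1/3}\ip{sW^*\mathsf RW\xi}{\xi}\le2s^{-1/3}|\xi|^2 .
\]

\subsubsection{Proof of (2)}
Letting $s\to\infty$ in \eqref{dominate} shows that
$\ker V_Q\subset\ker\Sigma_Q$. So if $\ell$ is full in $Q=I\times J$, then
$M_\ell=W\xi$ on $I$ for some $\xi\in\HH_Q$. The same equality holds on every
$Z\subset I$. Thus $\Pi M_\ell=M_\ell$ in \eqref{isometry}.

\subsubsection{Proof of the first assertion of (1)}
Suppose that $j$ fails at $Q$. Take $s=8^j$, $\mathsf R=(1+sV_Q)^{-1}$ and
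$\mathsf R_-=(1+sV_Q^-)^{-1}$. The operator
$\mathsf B=\mathsf R_-^{1/2}\Sigma_Q\mathsf R_-^{1/2}$ has an eigenvalue greater
than $2^{-j}$. Since $s\,\omega(Q)\ge2^j$, we have
$\mathsf R\le\mathsf R_-^{1/2}(1+2^j\mathsf B)^{-1}\mathsf R_-^{1/2}$. Hence
\[
\tr\big(\Sigma_Q(\mathsf R_--\mathsf R)\big)\ge
\tr\big(\mathsf B-\mathsf B(1+2^j\mathsf B)^{-1}\big)\ge2^{-j-1}.
\]
Allowing the coordinates $(Q,\ell)$ does not raise the minimal cost of any segment
in $Q$. By \eqref{ridge}, it lowers the sum of the minimal costs over the flags of
the full lines by $2|Q|\tr(\Sigma_Q(\mathsf R_--\mathsf R))\ge2^{-j}|Q|$. By
\eqref{chain}, the total decrease at level $k$ is at most $E_{k+1}-E_k$, where
$E_{k+1}$ is read as $2|P|$ if $k$ is the top level. Therefore
$\sum_{Q:\ j\text{ fails at }Q}|Q|\le2^{j+1}|P|$, and
\[
\sum_Q\omega(Q)|Q|\le\sum_{j\ge1}4^{-j}2^{j+1}|P|=2|P| .
\]
This proves Proposition \ref{prop-model}. \qed

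\section{Proof of Theorem A}\label{sec-proof}

We first show how the model is used in the simplest case. The general case does
not depend on it.

\subsection{Chains of finite subgroups}
Let the $F_k$ be increasing subgroups, and take the cosets $F_kt\times F_ky$ as the
cells of level $k$. Every line is full in every cell that it meets. By
\eqref{inner} and Proposition \ref{prop-model}(2),
\[
\A_k(w)=\int_0^\infty\ip{b^s_k(w,1)}{b^s_k(w,2)}\frac{ds}s .
\]
Fix $s\ge1$ and put $\kappa=s^{-1/12}$. The integrand is within $4\kappa$ of its
value at the least level $\ge k$ at which one of the two flags at $w$ has a
stopping segment. As $w$ runs along a segment, the other line through $w$ runs once
through all lines of its type in the cell. So by (3) and (5), the squares of the
values at stopping segments, summed over $w\in P$, give
$O(s^{-1/3}\kappa^{-2}|P|)$. Hence
\[
\sum_{w\in P}\max_k|\ip{b^s_k(w,1)}{b^s_k(w,2)}|=O(s^{-1/12}|P|).
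\]
Large $s$ are thus negligible at most sites, and so are small $s$ by (1). The
remaining part of the integral has few jumps by (5).

\subsection{General case}
Fix $\delta$, a realization of the random grid of Section \ref{ssec-random}, a top
cell $P$ and its model. We shall prove the following deterministic statement.

\begin{prop}\label{prop-main}
There is an integer $R\le C\ep^{-2}\delta^{-1}\log^3(1/\ep\delta)$, depending only on
$\ep,\delta,C_0,\theta$, with the following property. For all but $\delta|P|/2$ sites
$w\in P$, the sequence $\A_n(w)$, restricted to the indices captured at $w$, has
fewer than $R$ jumps of size $\ep$.
\end{prop}

\subsubsection{Notation}
Let $\Lambda=\max(m,16/\delta)$ and
$P_\Lambda=\{w\in P:\sum_{Q\ni w}\omega(Q)\le\Lambda\}$. By Proposition
\ref{prop-model}(1),
\begin{equation}\label{heavy}
|P\setminus P_\Lambda|\le\delta|P|/8 .
\end{equation}
Call a cell \emph{light} if its mass is at most $2\Lambda$. If $w\in P_\Lambda$ and
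$g$ is good for $(w,n)$, then the cells of level $n-m$ containing $p_1$ and $p_2$ are
light, since by (G2) their masses are at most $\Lambda+2m/3$. Put
\[
\lambda(s)=\min(2\Lambda s,\,1,\,2s^{-1/3}),\qquad
L=\int_0^\infty\lambda(s)^{1/2}\frac{ds}s=8+\log(16\Lambda),
\]
and $\|\bu\|_\lambda^2=\int_0^\infty\lambda(s)^{1/2}|u^s|^2\,ds/s$ for $\bu\in\HH$.
For a light cell $Q=I\times J$ we have
\begin{align}
\sum_{\ell\in\LL(Q)}\ip{\xi}{b^s(\ell,Q)}^2&\le2|J|\,\lambda(s)|\xi|^2,
\label{cov1}\\
\sum_{\ell\in\LL(Q)}\ip{\bu}{\bb(\ell,Q)}^2&\le2|J|\,L\|\bu\|_\lambda^2 .
\label{cov2}
\end{align}
The first bound follows from Proposition \ref{prop-model}(1),(3) and \eqref{count}.
It implies the second, because
$\ip{\bu}{\bb}^2\le L\int\lambda(s)^{-1/2}\ip{u^s}{b^s}^2ds/s$.

\subsubsection{The partners of a line}
The next lemma uses the invariance of $F_n$ on both sides.

\begin{lem}\label{lem-spread}
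Let $n$ be an index, and let a vector $\xi(p)\in\HH_0$ be given for each flag. Then
\[
\sum_{w\in P_\Lambda}\E^*\Big(\ip{\xi(p_1)}{b^s_{n-m}(p_2)}^2+
\ip{\xi(p_2)}{b^s_{n-m}(p_1)}^2\Big)\le2\lambda(s)\sum_p|\xi(p)|^2 .
\]
For vectors $\bu(p)\in\HH$ paired with $\bb_{n-m}$, the same sum is at most
$2L\sum_p\|\bu(p)\|_\lambda^2$.
\end{lem}

\begin{proof}
Fix $p_1$, with site $(z,y)$. The pairs $(w,g)$ which lead to $p_1$ are determined by
$g$, and $p_2$ has site $(z,gy)$. Group the good $g$ by the atom $J=\J_{n-r}(gy)$.
Within one group, the lines of $p_2$ are distinct, and by (G3) they are full in the
light cell $\I_{n-m}(z)\times J$. By \eqref{cov1} the group contributes at most
$2\lambda(s)|\xi(p_1)|^2|J|/|F_n|$. By (G1) we have
$J\subset B_{n-r}^2gy\subset F_ny$, so the sizes $|J|$ add up to at most $|F_n|$.

Now fix $p_2$, with site $(z,y)$. Then $p_1$ has site $(z,g^{-1}y)$, and
$\J_{n-r}(g^{-1}y)\subset F_n^{-1}y$ by (G1). The same argument applies. For the last
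assertion use \eqref{cov2}.
\end{proof}

\subsubsection{Passing to the fine level}
The flags $p_1$ and $p_2$ usually lie in different cells of level $n-m$, so
Proposition \ref{prop-model}(2) does not apply to their vectors $\bb_{n-m}$. The
error is square summable.

\begin{lem}\label{lem-error}
We have
\[
\sum_n\sum_{w\in P_\Lambda}\E^*
\big|\Gamma_n(w,g)-\ip{\bb_{n-m}(p_1)}{\bb_{n-m}(p_2)}\big|^2\le120\,mL^2|P| .
\]
\end{lem}

\begin{proof}
Fix $n$, and write $\bb=\bb_{n-m}$ and $\bd=\bb_{n-m,n+m}-\bb_{n-m}$. For good $g$,
both segments $\sigma_{n-m}(p_i)$ have the set of times $\I_{n-m}(gt)$. So Proposition
\ref{prop-model}(2), with $k=n-m$ and $k'=n+m$, gives
\begin{equation}\label{three}
\Gamma_n(w,g)-\ip{\bb(p_1)}{\bb(p_2)}=
\ip{\bd(p_1)}{\bb(p_2)}+\ip{\bb(p_1)}{\bd(p_2)}+\ip{\bd(p_1)}{\bd(p_2)} .
\end{equation}
Let $Y_n=\sum_p\|\bd(p)\|_\lambda^2$. By Lemma \ref{lem-spread}, the squares of the first
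two terms contribute at most $2LY_n$ together.

For the third term, let $Q=I\times J$ be a light cell of level $n-m$. Let $\LL^+(Q)$ be
the set of lines which are full both in $Q$ and in the cell of level $n+m$ above it.
Write $\bb_\ell,\bd_\ell$ for the vectors of such a line in $Q$. For
$\ell,\ell'\in\LL^+(Q)$, two applications of Proposition \ref{prop-model}(2) give
\[
\ip{\bb_\ell+\bd_\ell}{\bb_{\ell'}+\bd_{\ell'}}=\ip{M_\ell}{M_{\ell'}}_I
=\ip{\bb_\ell}{\bb_{\ell'}} .
\]
Thus $\ip{\bd_\ell}{\bd_{\ell'}}=-\ip{\bd_\ell}{\bb_{\ell'}}-\ip{\bb_\ell}{\bd_{\ell'}}$.
Consider the operator
$\Delta_Q=|J|^{-1}\sum_{\ell\in\LL^+(Q)}\bd_\ell\otimes\bd_\ell$ on $\HH$. By
\eqref{cov2}, its Hilbert--Schmidt norm satisfies
\[
\|\Delta_Q\|_{HS}^2\le\frac4{|J|^2}\sum_{\ell,\ell'}\ip{\bd_\ell}{\bb_{\ell'}}^2
\le\frac{8L}{|J|}\sum_\ell\|\bd_\ell\|_\lambda^2 .
\]
Each of these lines has $|I|$ flags in $Q$. Hence
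$\sum_Q|Q|\,\|\Delta_Q\|_{HS}^2\le8LY_n$.

A pair $(w,g)$ with $g$ good is determined by the common time of $p_1,p_2$ and their two
lines. These lines belong to $\LL^+(Q)$ and $\LL^+(Q')$ for light cells $Q=I\times J$ and
$Q'=I\times J'$, and by (G1)
\[
J'J^{-1}\subset B_{n-r}^2\,g\,B_{n-r}^2\subset F_n .
\]
Summing over all pairs of light cells with a common side $I$ and
$J'J^{-1}\subset F_n$, we obtain
\begin{align*}
\sum_{w\in P_\Lambda}\E^*\ip{\bd(p_1)}{\bd(p_2)}^2
&\le\frac1{|F_n|}\sum_{Q,Q'}|I||J||J'|\tr(\Delta_Q\Delta_{Q'})\\
&\le\frac1{2|F_n|}\sum_{Q,Q'}|I||J||J'|
\big(\|\Delta_Q\|_{HS}^2+\|\Delta_{Q'}\|_{HS}^2\big).
\end{align*}
For fixed $Q$ the sizes $|J'|$ add up to at most $|F_n|$, and the same is true with the
roles reversed. So the last expression is at most $8LY_n$.

By \eqref{three}, the index $n$ contributes at most $30LY_n$. Finally
$\sum_nY_n\le4mL|P|$ by Proposition \ref{prop-model}(4).
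\end{proof}

\subsubsection{A maximal inequality}
For $s>0$ put
\[
h^s_n(w)=\E^*|\ip{b^s_{n-m}(p_1)}{b^s_{n-m}(p_2)}|,\qquad
H^s(w)=\max\{h^s_n(w):\ n\text{ is captured at }w\},
\]
where the maximum of the empty set is $0$.

\begin{lem}\label{lem-max}
For every $s>0$, $\ \sum_{w\in P_\Lambda}H^s(w)\le Cm\lambda(s)^{1/4}|P|$.
\end{lem}

\begin{proof}
We drop $s$ from the notation. Put $\kappa=\lambda^{1/4}\le1$, and take the stopping
segments of Proposition \ref{prop-model}(5). Their total size is at most
$4|P|\kappa^{-2}$. We single out a small set of pairs (flag, index) at which the inner
product must be examined.

\medskip\noindent\emph{Step 1: alarms.}
Let $\mathcal S_n$ be the set of flags with a stopping segment of some level in
$[n-m,n+m)$. Then $\sum_n|\mathcal S_n|\le8m|P|\kappa^{-2}$. By \eqref{sameseg}, if $g$ is
good for $(w,n)$, then
\begin{equation}\label{nostop}
p_i\notin\mathcal S_n\quad\Longrightarrow\quad
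|b_{n-m}(p_i)-b_{n+m}(w,i)|\le2\kappa .
\end{equation}
For an index $n$, call a segment of level $n-m$ \emph{exposed} if it contains a flag $p$
such that $gp\in\mathcal S_n$ for at least $|F_n|/8$ elements $g\in F_n$. If $p'$ is any
flag of this segment, then $p=ap'$ with $a\in B_{n-m}^2$, and $F_n^\circ a\subset F_n$. By
\eqref{interior}, $gp'\in\mathcal S_n$ for at least $|F_n|/16$ elements $g\in F_n$. Double
counting shows that the exposed segments of level $n-m$ have total size at most
$16|\mathcal S_n|$.

Say that $p$ has an \emph{alarm at level $k$} if $\sigma_k(p)$ is stopping or exposed. There
are at most $132m|P|\kappa^{-2}$ such pairs $(p,k)$, and every flag has an alarm at the top
level.

\medskip\noindent\emph{Step 2: due indices.}
Call an index $n$ \emph{usable} for $p$ if $p$ is rich at $n$ and its site lies in $D_n$.
This depends only on $\sigma_{n-m}(p)$. Call $n$ \emph{due} for $p$ if $p$ is rich at $n$
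and has an alarm at some level $\tau\ge n+m$ such that no index in $[n+2m,\tau-m)$ is usable
for $p$. This depends only on $\sigma_{n+m}(p)$.

So the flags for which $n$ is due form a union of segments of level $n+m$. By richness, $n$
is usable for at least half of them. For a given flag and a given alarm $\tau$, at most
$2m+1$ usable indices are due on account of $\tau$: apart from $\tau-m$, they all lie within
distance $2m-1$ of the largest usable index below $\tau-m$. Let $\mathcal U_n$ be the union
of $\mathcal S_n$ with the set of flags for which $n$ is due. We have shown that
\[
\sum_n|\mathcal U_n|\le Cm^2|P|\kappa^{-2}.
\]
Define $\Theta(w)\ge0$ by
\[
\Theta(w)^2=\sum_n\E^*\big(\mathbf 1_{\mathcal U_n}(p_1)+
\mathbf 1_{\mathcal U_n}(p_2)\big)\ip{b_{n-m}(p_1)}{b_{n-m}(p_2)}^2 .
\]
Lemma \ref{lem-spread} with $\xi=\mathbf 1_{\mathcal U_n}b_{n-m}$ gives
\begin{equation}\label{theta}
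\sum_{w\in P_\Lambda}\Theta(w)^2\le Cm^2\lambda\kappa^{-2}|P|=Cm^2\kappa^2|P| .
\end{equation}

\medskip\noindent\emph{Step 3: $H(w)\le12\kappa+3\Theta(w)$.}
Let $n$ be captured at $w$. Let $\tau\ge n+m$ be the least level at which one of the two
flags at $w$ has an alarm, and let $p=(w,i)$ be such a flag. If $n$ is due for $p$, then
$p_i\in\mathcal U_n$ for every good $g$ by \eqref{sameseg}, and so $h_n(w)\le\Theta(w)$.

Otherwise some index in $[n+2m,\tau-m)$ is usable for $p$. Let $n'$ be the largest one. Then
$n'$ is due for $p$, and $w\in D_{n'}$. Neither flag at $w$ has an alarm at a level in
$[n+m,\tau)$, and this range contains $n'-m$ and $n'+m$. So neither segment
$\sigma_{n'-m}(w,j)$, $j=1,2$, is exposed. It follows that at least half of the elements of
$F_{n'}$ are good for $(w,n')$ and have $p_1,p_2\notin\mathcal S_{n'}$. For these elements,
\eqref{nostop} and Proposition \ref{prop-model}(5) give
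\[
|b_{n'-m}(p_j)-b_{n+m}(w,j)|\le4\kappa\qquad(j=1,2).
\]
They also have $p_i\in\mathcal U_{n'}$. All the vectors have norm at most $1$, so
\[
\beta:=|\ip{b_{n+m}(w,1)}{b_{n+m}(w,2)}|\le8\kappa+\sqrt2\,\Theta(w).
\]
Now return to the index $n$. The good elements with $p_1$ or $p_2$ in $\mathcal S_n$
contribute at most $\Theta(w)$ to $h_n(w)$. By \eqref{nostop}, the others contribute at most
$\beta+4\kappa$. This proves Step 3. The lemma follows from \eqref{theta} and the
Cauchy--Schwarz inequality.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop-main}}
For $s_0\ge2$, the integral of $\lambda(s)^{1/4}ds/s$ over the complement of $[1/s_0,s_0]$ is
at most $C\Lambda s_0^{-1/12}$. By Lemma \ref{lem-max}, Markov's inequality and
\eqref{heavy}, we can choose $s_0$ with $\log s_0\le C\log(1/\ep\delta)$ and a set
$P'\subset P_\Lambda$ with $|P\setminus P'|\le\delta|P|/4$ such that
\begin{equation}\label{tail}
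\int_{s\notin[1/s_0,s_0]}H^s(w)\frac{ds}s\le\frac\ep8\qquad(w\in P').
\end{equation}
Let $\bc_k(p)$ be the restriction of $\bb_k(p)$ to $[1/s_0,s_0]$, so that
$\|\bc_k(p)\|\le1$. Put $\Phi_k(w)=\ip{\bc_k(w,1)}{\bc_k(w,2)}$ and
\[
\rho_n(w)=\E^*\Big(\big|\Gamma_n(w,g)-\ip{\bb_{n-m}(p_1)}{\bb_{n-m}(p_2)}\big|
+\sum_{i=1}^2\|\bc_{n-m}(p_i)-\bc_{n+m}(p_i)\|\Big).
\]
For fixed $g$ the maps $w\mapsto p_i$ are injective. So Lemma \ref{lem-error} and Proposition
\ref{prop-model}(4) give
\begin{equation}\label{rho}
\sum_n\sum_{w\in P'}\rho_n(w)^2\le Cm(L^2+\log s_0)|P|\le C|P|\log^3\frac1{\ep\delta}.
\end{equation}
Let $n$ be captured at $w\in P'$. For good $g$ we have $\bc_{n+m}(p_i)=\bc_{n+m}(w,i)$, and
$\E^*1\ge1-\eta$. Together with Lemma \ref{lem-capture}(2) and \eqref{tail}, this yields
\[
|\A_n(w)-\Phi_{n+m}(w)|\le2\eta+\ep/8+\rho_n(w).
\]

Suppose that $n<n'$ are captured at $w\in P'$ and $|\A_n(w)-\A_{n'}(w)|>\ep$. Then either
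$\max(\rho_n(w),\rho_{n'}(w))>\ep/8$, or $|\Phi_{n+m}(w)-\Phi_{n'+m}(w)|>\ep/4$. In the second
case one of the flags at $w$ has a stopping segment for $\bc$, with $\kappa=\ep/16$, at a level
in $[n+m,n'+m)$. For distinct jumps these ranges are disjoint, and each index is an endpoint
of at most two jumps. By \eqref{rho} and Proposition \ref{prop-model}(5), the numbers of jumps
along captured indices, summed over $w\in P'$, are at most
$C\ep^{-2}|P|\log^3(1/\ep\delta)$. Markov's inequality finishes the proof. \qed

\subsubsection{Transference}
Let $R$ be as in Proposition \ref{prop-main}. Let $X_N$ be the set of points $x$ for which
$(\A_{F_n}(x))_{m<n\le N}$ has $2R$ jumps of size $\ep$. Fix $x$ and a site $w=(t,y)$ with
$T^tS^yx\in X_N$, and choose $2R$ jumps of $(\A_n(w))_{m<n\le N}$. By Lemma
\ref{lem-capture}(1), each of them has an endpoint which is not captured at $w$ with
probability at most $10\eta\le1/4$. So with probability at least $1/2$ there are $R$ jumps
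along captured indices.

Let $F\subset G$ be finite and $K=B_{N+m+r}^2$. The top cells which meet $F\times F$ are
disjoint and lie in $KF\times KF$. Apply Proposition \ref{prop-main} to each of them and take
the expectation over the grid. This gives
\[
\tfrac12\,|\{(t,y)\in F\times F:\ T^tS^yx\in X_N\}|\le\tfrac\delta2\,|KF|^2 .
\]
Integrating in $x$, we get $\mu(X_N)\le\delta|KF|^2/|F|^2$. Since $G$ is amenable,
$\mu(X_N)\le\delta$. Now let $N\to\infty$. At most $m$ jumps begin at one of the first $m$
terms, so
\[
\mu\{x:\ \NN_\ep(x)\ge2R+m\}\le\delta .
\]
This proves Theorem A. \qed

\appendix

\section{Two ergodic theorems for amenable groups}

A F{\o}lner sequence $(F_n)$ is \emph{tempered} if
$\sup_n|\bigcup_{k<n}F_k^{-1}F_n|/|F_n|<\infty$.

\begin{thm}[Lindenstrauss \cite{Lin}]\label{thm-Lin}
Let $(F_n)$ be a tempered F{\o}lner sequence, and let $T$ be a measure preserving action of $G$
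on a Lebesgue probability space. For $f\in L^1$, the averages
$|F_n|^{-1}\sum_{g\in F_n}f(T^gx)$ converge a.e. to the conditional expectation of $f$ on the
invariant sets.
\end{thm}

\begin{thm}[Bergelson--McCutcheon--Zhang \cite{BMZ}]\label{thm-BMZ}
Let $(F_n)$ be a F{\o}lner sequence and $(X,\mu,T,S)$ a system. For bounded $f_1,f_2$, the
averages $\A_{F_n}$ converge in $L^2(\mu)$. If $\mu(A)>0$, then
\[
\lim_{n\to\infty}\frac1{|F_n|}\sum_{g\in F_n}
\mu\big(A\cap(T^g)^{-1}A\cap(T^gS^g)^{-1}A\big)>0 .
\]
\end{thm}

Two F{\o}lner sequences can be interleaved, so the mean limit $\bar f$ does not depend on the
sequence.

\end{document}
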